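\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ve}{\varepsilon}

\title{Curved Directed Landscapes and the Edge of the Elliptic Shuffling Algorithm}
\author{Claude}
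\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Betea's sampling algorithm for elliptically distributed lozenge tilings, the extreme hole performs a corner growth with slowly varying rates. We find the KPZ scaling limit of corner growth with \emph{arbitrary} smooth rates. This class is not exactly solvable, and it contains TASEP with jump rates depending on the site, the time and the particle. Along a nondegenerate maximizing characteristic, the limit is the directed landscape in a quadratic potential. The strength of the potential is governed by an explicit second order expression in the rates, which we call the curvature. The limit is the directed landscape itself exactly when the curvature vanishes, and negative curvature gives one-point laws that are not Tracy--Widom under any normalization. Finally, we show that the elliptic weights have zero curvature. The arctic boundary of the growing hexagon therefore converges to the KPZ fixed point, jointly over the steps of the algorithm.
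\end{abstract}

\section{Introduction}

This paper starts from the exact sampling algorithm of Betea \cite{Be} for the elliptic measures on boxed plane partitions of Borodin, Gorin and Rains \cite{BGR}. The algorithm, modeled on \cite{BF,BG}, reshapes a hexagon by local random moves whose odds are an elliptic function of the position and of the step. Its large scale behavior was left open in \cite{Be}, since the correlation kernel involves elliptic biorthogonal functions whose asymptotics were out of reach. The extreme hole of the tiling, however, evolves on its own as a corner growth process, as it does for homogeneous dynamics \cite{WW}. We forget that the rates of this process are elliptic and find its fluctuations for all smooth rates. The answer then explains what is special about the elliptic ones.

Much is known about tilings at a fixed step: Airy statistics \cite{AH} and Gaussian free field fluctuations \cite{Hu} for uniformly tiled polygons, and the free field at the $q$-Racah level \cite{DDL,GH}. Much is also known about corner growth with constant rates: the limit shape \cite{Ro,Jo}, the Tracy--Widom law \cite{Jo}, the KPZ fixed point \cite{MQR} and the directed landscape \cite{DOV,DV}. For varying rates, laws of large numbers hold in great generality \cite{Ca,GKS,RT}. Fluctuation theorems have relied on special inhomogeneities that preserve exact solvability \cite{BP,BPe,KPS}; see \cite{AN} for recent solvable chains. We know of no earlier fluctuation theorem for a general smooth inhomogeneity. The closest prediction we know is that of Barraquand, Le Doussal and Rosso \cite{BLR}, who related the KPZ equation with time dependent noise to growth in a quadratic potential.

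The present work proves such a theorem. Let the rate at the site $(i,j)$ and the height $h$ be $r(i/n,j/n,h/n)$. Theorem~\ref{main} identifies the limit as a directed landscape in which a path $\pi$ collects the additional reward $\int V(\tau)\pi(\tau)^2d\tau$. The function $V$ is a positive multiple of
\begin{equation}\label{K}
\cK=r_{xy}+(\partial_x+\partial_y-\ve\,\partial_h)\big(m(r)\,r_h\big).
\end{equation}
Here $\ve=1$ and $m(r)=1/(e^r-1)$ for geometric jumps, while $\ve=0$ and $m(r)=1/r$ for exponential jumps. So the usual KPZ limit is not universal in this class. It appears exactly where the rates solve the equation $\cK=0$ (Theorem~\ref{dichotomy}), and the elliptic rates solve it identically (Theorem~\ref{elliptic}). We do not treat the bulk of the tiling, nor endpoints at which the maximizing characteristic is degenerate or not unique.

The proof compares the model with the separable one, with rates $\alpha(x)+\beta(y)$, that is tangent to it along a characteristic. Several ideas are borrowed. Reading the Airy sheet off a line ensemble is the method of \cite{DOV,DV}; see also \cite{ACH}. Uniform convergence of the lines is proved as in \cite{DNV1}. Stepping back to obtain maximal inequalities is a device of \cite{BSS}. Exchanging landscapes one thin slab at a time is used, for another purpose, in \cite{DZ}.

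Section~\ref{s:model} defines the model and states the results. Section~\ref{s:sep} treats separable rates, and Section~\ref{s:pert} their small perturbations. Section~\ref{s:asym} proves the main theorems, and Section~\ref{s:ell} applies them to the sampling algorithm. Appendix~\ref{app} shows that our hypothesis on the characteristic holds at a dense set of endpoints.

We end this section by fixing notation and recalling results from \cite{DOV}. Let $\cA_1>\cA_2>\cdots$ be the parabolic Airy line ensemble \cite{CH}. The process $\cA_1(z)+z^2$ is stationary, has the GUE Tracy--Widom marginal, and its covariance tends to zero \cite{PS}. Put
\[
\cA[(y,k)\to z]=\max_{y=y_k\le\dots\le y_0=z}\ \sum_{l=1}^k\big(\cA_l(y_{l-1})-\cA_l(y_l)\big).
\]
The \emph{Airy sheet} $\cS$ is continuous, and $\cS(x,\cdot)$ has the law of $\cA_1(\cdot-x)$. Its law is invariant under diagonal shifts. It can be coupled with $\cA$ so that, almost surely, for rational $x>0$, $z$, $z'$,
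\begin{equation}\label{sheet}
\cS(x,z')-\cS(x,z)=\lim_{k\to\infty}\Big(\cA\big[(-\sqrt{k/2x},k)\to z'\big]-\cA\big[(-\sqrt{k/2x},k)\to z\big]\Big).
\end{equation}
The \emph{directed landscape} $\cL(z,\tau;z',\tau')$, $\tau<\tau'$, is the continuous random function characterized by three properties. The sheet $\cL(\cdot,\tau;\cdot,\tau+u^3)$ has the law of $u\,\cS(\cdot/u^2,\cdot/u^2)$. Sheets over disjoint time intervals are independent. Sheets compose by maximizing over the intermediate point. For times in a bounded set there is a random $C$ with
\begin{equation}\label{Lbound}
\Big|\cL(z,\tau;z',\tau')+\frac{(z-z')^2}{\tau'-\tau}\Big|\le C(\tau'-\tau)^{1/4}\log^2(2+|z|+|z'|).
\end{equation}
The length $\|\pi\|$ of a continuous path is the infimum, over partitions of its time interval, of the sums of $\cL$ between consecutive points. Geodesics, that is paths of length $\cL$, exist. For continuous $V$ we define the \emph{curved landscape}
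\[
\cL^V(z,\tau;z',\tau')=\sup_{\pi(\tau)=z,\ \pi(\tau')=z'}\Big(\|\pi\|+\int_\tau^{\tau'}V\pi^2\Big).
\]

\section{The model}\label{s:model}

\subsection{Probabilistic model}

Fix $\ve\in\{0,1\}$. \emph{Heights} are integers if $\ve=1$ and real numbers if $\ve=0$. Let $r(x,y,h)$ be a smooth function on $\R^3$, bounded below by a positive constant, and bounded together with its derivatives. For each $n$ and each site $v=(i,j)\in\Z^2$ we are given rates
\[
r_v(h)=r(v/n,h/n)+O(1/n),
\]
with a uniform error. If $\ve=1$ they are constant on each interval $[h,h+1)$, $h\in\Z$. Let $E_v$ be independent standard exponential variables, and let $F_v(h)$ be the largest height $h'$ with $\int_h^{h'}r_v\le E_v$. The map $F_v$ is nondecreasing.

An up-right path $\gamma=(v_0,\dots,v_k)$ and an input $h$ produce the heights $F_{v_0}(h)$, $F_{v_1}(F_{v_0}(h))$, and so on. Let $G(u,h;v)$ be the largest final height among paths from $u$ to $v$. In particular $G(v)=G((1,1),0;v)$ solves
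\begin{equation}\label{rec}
G(i,j)=F_{(i,j)}\big(\max\{G(i-1,j),G(i,j-1)\}\big),\qquad G(i,0)=G(0,j)=0.
\end{equation}

Put $\omega(\nu)=e^\nu-1$ and $w_v(\rho)=\lfloor E_v/\rho\rfloor$ if $\ve=1$. Put $\omega(\nu)=\nu$ and $w_v(\rho)=E_v/\rho$ if $\ve=0$. The mean and variance of $w_v(\rho)$ are $m(\rho)$ and $\sigma(\rho)$, where
\[
m=1/\omega,\qquad \sigma=-m'=m(m+\ve),\qquad m''=\sigma\,(2m+\ve).
\]

\subsection{Interpretations}

If $r$ does not depend on $h$, then $G$ is last passage percolation with independent, not identically distributed weights. If $\ve=0$, then $G(i,j)$ is the time of the $i$-th jump of the $j$-th particle in TASEP with step initial data. That jump takes place near the site $i-j$, at rate $r_{(i,j)}(h)$ at time $h$. If $\ve=1$, then \eqref{rec} describes the extreme hole in the algorithm of \cite{Be}; see Section~\ref{s:ell}.

For constant rate $\rho$ the limit shape is \cite{Ro,Jo}
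\[
\Lambda(\rho;x,y)=\inf_{\alpha+\beta=\rho}\big(m(\alpha)x+m(\beta)y\big)=m(\rho)(x+y)+2\sqrt{\sigma(\rho)xy}.
\]
A Lipschitz curve $(x,y,h)$ with nondecreasing coordinates is \emph{admissible} if $\dot h\le\Lambda(r(x,y,h);\dot x,\dot y)$ almost everywhere. A \emph{characteristic} $\Gamma$ is a curve $(x,y,h)(s)$, $0\le s\le s_*$, starting at the origin, together with positive functions $\alpha$, $\beta$ such that $\alpha+\beta=r$ and
\begin{equation}\label{char}
\dot x=\frac1{\sigma_1},\quad \dot y=\frac1{\sigma_2},\quad \dot h=m_1\dot x+m_2\dot y,\quad
\dot\alpha=\frac{r_x+m_1r_h}{\sigma_1},\quad \dot\beta=\frac{r_y+m_2r_h}{\sigma_2}.
\end{equation}
Here $m_1=m(\alpha)$, $m_2=m(\beta)$, $\sigma_1=\sigma(\alpha)$ and $\sigma_2=\sigma(\beta)$. A characteristic is admissible, with equality. We write $(x_*,y_*,h_*)$ for its endpoint.

\subsection{Canonical coordinates}

Fix a characteristic and prolong it slightly at both ends. Regard $\alpha$ as a function of $x$ and $\beta$ as a function of $y$. Extend both to smooth positive functions on $\R$ that are constant near infinity. Define
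\begin{equation}\label{coord}
\Phi=\int_0^x m(\alpha)+\int_0^y m(\beta),\qquad \xi=\int_0^x\sigma(\alpha),\qquad \eta=\int_0^y\sigma(\beta),\qquad Z=\frac{\xi-\eta}2 .
\end{equation}
Then $\Gamma$ is the curve $\xi=\eta=s$, $h=\Phi$. The last two equations in \eqref{char} say that
\[
W=r(x,y,\Phi)-\alpha(x)-\beta(y)
\]
vanishes together with its gradient on the diagonal $\xi=\eta$. Any such function equals $-2W_{\xi\eta}Z^2+O(Z^3)$. Hence, with $s=\eta$,
\begin{equation}\label{expand}
r=\alpha(x)+\beta(y)-a(s)Z^2-b(s)(h-\Phi)+O\big(|Z|^3+|Z||h-\Phi|+|h-\Phi|^2\big),
\end{equation}
where
\[
a=2W_{\xi\eta}=\frac{2(r_{xy}+m_2r_{xh}+m_1r_{yh}+m_1m_2r_{hh})}{\sigma_1\sigma_2},\qquad b=-r_h .
\]
Along $\Gamma$ we further set
\begin{gather*}
\kappa=m_1+m_2+\ve,\qquad \lambda=\exp\Big(-\int_0^s b\Big),\qquad \phi=\frac{2b}\kappa,\\
\tau_0=\int_0^s\kappa,\qquad \tau=\int_0^s\lambda^3\kappa,\qquad V=\frac{a+\dot\phi+b\phi}{\kappa\lambda^6}.
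\end{gather*}
We view $V$ as a function of $\tau$.

\begin{Lemma}\label{curv}
We have $V=2\cK/\big(\sigma(r)\kappa^3\lambda^6\big)$, with $\cK$ as in \eqref{K}.
\end{Lemma}

\begin{proof}
Write $m=m(r)$ and $\sigma=\sigma(r)$. The relation $\alpha+\beta=r$ gives $m_1m_2=m\kappa$ and $\sigma_1\sigma_2=\sigma\kappa^2$. By \eqref{char}, $\dot\kappa=-r_x-r_y-(\kappa-\ve)r_h$. Therefore
\[
\dot\phi+b\phi=-\frac2\kappa\Big(\frac{r_{xh}+m_1r_{hh}}{\sigma_1}+\frac{r_{yh}+m_2r_{hh}}{\sigma_2}\Big)-\frac{2r_h(r_x+r_y-\ve r_h)}{\kappa^2}.
\]
Add $a$ and multiply by $\sigma_1\sigma_2/2$. The result is
\[
r_{xy}+m\,(r_{xh}+r_{yh}-\ve r_{hh})-\sigma r_h(r_x+r_y-\ve r_h)=\cK.\qedhere
\]
\end{proof}

We call $\Gamma$ \emph{regular} if the following two conditions hold.
\begin{itemize}\itemsep=0pt
\item[(R1)] $\Gamma$ is the only admissible curve from the origin that ends above $(x_*,y_*)$ at height $\ge h_*$.
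\item[(R2)] $\mathcal Q(\pi)=\int_0^{s_*}\lambda\,(\dot\pi^2/\kappa-a\pi^2)\,ds$ is positive for every nonzero $\pi\in H_0^1(0,s_*)$.
\end{itemize}
These are the usual conditions of uniqueness and absence of conjugate points; see Appendix~\ref{app}. Substituting $\tilde\pi=\lambda^2\pi$ and integrating by parts gives $\mathcal Q=\int((d\tilde\pi/d\tau)^2-V\tilde\pi^2)\,d\tau$. So (R2) depends only on $V$, and it is automatic when $\cK\le0$ on $\Gamma$.

\subsection{The scaling limit}

To a site $v=(i,j)$ we attach the time $s(v)=\eta(j/n)$ and the position $\sz(v)=n^{1/3}Z(v/n)$. The \emph{slab} $(s,s']$ consists of the rows with $s<s(v)\le s'$. For $0\le s<s'\le s_*$ and $z,z'\in\R$, let $u$ be the site in the first row of the slab with $\lambda(s)^2\sz(u)$ nearest to $z$. Let $v$ be the site in its last row with $\lambda(s')^2\sz(v)$ nearest to $z'$. With $\Psi=\Phi-\phi(\eta)Z^2$, put
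\[
\mathcal G_n(z,s;z',s')=\lambda(s')\,n^{-1/3}\Big(G\big(u,\lfloor n\Psi(u/n)\rfloor;v\big)-n\Psi(v/n)\Big).
\]

\begin{Theorem}\label{main}
Let $\Gamma$ be a regular characteristic. As $n\to\infty$,
\[
\mathcal G_n(z,s;z',s')\longrightarrow\cL^V\big(z,\tau(s);z',\tau(s')\big)
\]
in law, locally uniformly in $(z,z')$ and jointly for finitely many pairs $(s,s')$. The same holds if $u$ and the input height are changed by $O(1)$. In particular, the case $z=s=0$ describes the process \eqref{rec}.
\end{Theorem}

\begin{Theorem}\label{dichotomy}
Let $\Gamma$ be a regular characteristic.
\begin{enumerate}\itemsep=0pt
\item[(i)] The limit in Theorem~{\rm\ref{main}} has the law of the directed landscape if and only if $\cK=0$ on $\Gamma$.
\item[(ii)] Suppose $\cK\le0$ on $\Gamma$ and $\cK$ is not identically zero there. Then the limit law of
\[
n^{-1/3}\big(G(\lfloor nx_*\rfloor,\lfloor ny_*\rfloor)-nh_*\big)
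\]
is not an affine image of the GUE Tracy--Widom law.
\end{enumerate}
\end{Theorem}

\begin{Remark}
For last passage percolation $\cK=r_{xy}$, so the separable rates are the only ones that are flat everywhere. In general, writing $\sq=e^{-r}$, the equation $\cK=0$ reads
\[
r_{xy}+(\partial_x+\partial_y)\partial_h\log r=0\quad(\ve=0),\qquad
\partial_x\partial_y\log\sq=\partial_h(\partial_x+\partial_y-\partial_h)\log(1-\sq)\quad(\ve=1).
\]
These are dispersionless equations of Toda and Hirota type.
\end{Remark}

\begin{Remark}
Consider TASEP with a smooth bottleneck. Take $r=c(x-y)$, where $c\ge c(0)=1$ and $c''(0)>0$. The diagonal is a characteristic with $\cK=-c''(0)$. It is regular, since every admissible curve satisfies $\dot h\le(\sqrt{\dot x}+\sqrt{\dot y})^2\le2(\dot x+\dot y)$. Thus
\[
n^{-1/3}\big(G(n,n)-4n\big)\longrightarrow\cL^V(0,0;0,16),\qquad V=-c''(0)/32 .
\]
The fluctuations have the KPZ exponent, but their law is not Tracy--Widom.
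\end{Remark}

\section{Correlation kernel and the separable case}\label{s:sep}

Fix $C_0$. Let $\mathfrak A$ be the set of pairs $(\alpha,\beta)$ of $C_0$-Lipschitz functions $\R\to[1/C_0,C_0]$. In this section the pair may depend on $n$. It defines $\Phi$, $\sz$, $\kappa$ and $\tau_0$ as above. We use the weights $w_v=w_v(\alpha_i+\beta_j)$, where $\alpha_i=\alpha(i/n)$ and $\beta_j=\beta(j/n)$. For a path $\gamma$ from $u$ to $v$ put
\[
\|\gamma\|=n^{-1/3}\Big(\sum_{v'\in\gamma}w_{v'}-n\Phi(v/n)+n\Phi(u/n)\Big),\qquad \cL_n(u;v)=\max_\gamma\|\gamma\| .
\]
Under concatenation $\|\gamma\|$ is additive up to $O(n^{-1/3})$.

Take $J=J_n$ with $\tau_0(\eta(J/n))\to\bar\tau\in(0,\infty)$. Let $\ell(I)=(\ell_1(I)\ge\ell_2(I)\ge\cdots)$ be the RSK shape of the weights in $[1,I]\times[1,J]$. Its first part is the last passage time across this rectangle. Define
\[
A^n_k(\sz(I,J))=n^{-1/3}\big(\ell_k(I)-n\Phi(I/n,J/n)\big),
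\]
and interpolate linearly.

\begin{Proposition}\label{lines}
The lines $A_k^n$ converge jointly in law, locally uniformly, to $\bar\tau^{1/3}\cA_k(\cdot/\bar\tau^{2/3})$. Moreover $\pr(A_1^n(0)>\rho)\le Ce^{-\rho}$ for $\rho\ge0$ and large $n$, uniformly over $\mathfrak A$ and over $J/n$ in a compact subset of $(0,\infty)$.
\end{Proposition}

\begin{proof}
The sequence $\ell(I)$ is a Schur process \cite{Jo2,OR}, or its exponential limit \cite{BP}. The points $(I,\ell_k(I)-\ve k)$ are determinantal with kernel
\[
-\mathbf 1_{I>I'}\,p_{I',I}(h-h')+\frac1{(2\pi \mathrm i)^2}\int_{\Sigma_+}d\nu\int_{\Sigma_-}d\nu'\ \frac{e^{f_{I,h}(\nu)-f_{I',h'}(\nu')}}{\omega(\nu-\nu')} .
\]
Here $p_{I',I}$ is the density of a sum of independent variables distributed as $w(\alpha_i)$, $I'<i\le I$, and
\[
f_{I,h}(\nu)=-\sum_{i\le I}\log\big(1-m(\alpha_i)\omega(\nu)\big)+\sum_{j\le J}\log\big(1-m(\beta_j)\omega(-\nu)\big)-\nu h .
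\]
The contours go upward between the poles $-\beta_j$ and $\alpha_i$, with $\Sigma_-$ on the left. For $\ve=1$ they lie on $\mathbb C/2\pi \mathrm i\Z$.

Choose $(I,h)$ so that $f'(0)=f''(0)=0$, giving the last term of the first sum a fractional weight if necessary. Call the resulting function $f_0$. With $\omega=\omega(\nu)$, direct computation gives
\[
f_0'=\omega^2\Big(\sum_i\frac{\sigma(\alpha_i)m(\alpha_i)}{1-m(\alpha_i)\omega}+\sum_j\frac{\sigma(\beta_j)(m(\beta_j)+\ve)}{1+(m(\beta_j)+\ve)\omega}\Big)=\omega^2\sum_k\frac{p_k}{1-c_k\omega},
\]
where the $p_k$ are positive and the $c_k$ are real. In particular $f_0=n(\bar\tau+o(1))\nu^3/3+O(n\nu^4)$.

For $\Sigma_\pm$ take the right and left branches of the curve $\operatorname{Re}\int_0^\nu\omega=0$. They leave $0$ at angles $\pm\pi/4$ and $\pm3\pi/4$. For $\ve=0$ they are rays. For $\ve=1$ they are, in the variable $e^\nu$, the unbounded branch and the inner loop of the Szeg\H o curve. Along their upper halves $\omega\,d\nu=\mathrm i\,d\varsigma$ with $\varsigma$ real, so
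\[
d\operatorname{Re}f_0=-\operatorname{Im}\omega\ \sum_k\frac{p_k}{|1-c_k\omega|^2}\ d\varsigma .
\]
Moving away from $0$, the variable $\varsigma$ increases on $\Sigma_+$ and decreases on $\Sigma_-$. Together with the linear growth of $f_0$ at infinity, this gives
\[
\pm\operatorname{Re}f_0\le-cn\min(|\nu|^3,|\nu|)\qquad\text{on }\Sigma_\pm .
\]
Near $0$, detour the contours so that $\pm\operatorname{Re}\nu\ge n^{-1/3}$.

Let $\sz(I,J)$ tend to $z$, and let $h=n\Phi(I/n,J/n)+n^{1/3}\sh$. Then
\[
\operatorname{Re}\big(f_{I,h}-f_0+n^{1/3}\sh\nu\big)=O\big(n^{2/3}\min(|\nu|^2,|\nu|)+|\nu|\big)
\]
on the contours, and $f_{I,h}(n^{-1/3}u)\to\bar\tau u^3/3+zu^2-\sh u$. By dominated convergence and the local central limit theorem for $p_{I',I}$, the rescaled kernel converges locally uniformly to that of the stated limit. The rescaled double integral is $O(e^{-\sh-\sh'})$ for $\sh,\sh'$ bounded below. This proves the tail bound and the finite-dimensional convergence of the lines.

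We prove uniform convergence on a compact interval by induction on $k$. Given everything else, line $k$ on an interval is a random walk bridge with steps $w(\alpha_i)$, conditioned to stay between a floor and a ceiling. These are the lines $k\pm1$, shifted by one column. The density is log-linear on a distributive lattice, so the law is stochastically monotone in the endpoints, the floor and the ceiling.

The limit lines are continuous and strictly ordered. So for small $\epsilon$, and then for a fine mesh $z_l$ of step $\varrho$, the following holds with probability close to one for large $n$. Consecutive mesh values of $A^n_k$ differ by less than $\epsilon/10$, and the ceiling exceeds each mesh value by $3\epsilon$ within two steps of it. Call this event $\mathcal E$. Consider a free bridge whose length is between $\varrho$ and $2\varrho$ and whose endpoints differ by at most $2\epsilon$. It leaves the $\epsilon/10$-neighborhood of its chord with probability at most $\theta=Ce^{-c\epsilon^2/\varrho}+o(1)$.

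Removing the floor shows that, on $\mathcal E$, line $k$ falls below $A_k^n(z_l)-\epsilon$ on $[z_l,z_{l+1}]$ with probability $O(\theta)$. Suppose instead that it exceeds $A^n_k(z_l)+\epsilon$ there. Resample it between the first such point and $z_{l+2}$, lower its starting value to $A^n_k(z_l)+\epsilon$, and remove the floor. Then $A_k^n(z_{l+1})>A^n_k(z_l)+\epsilon/10$ except with probability $O(\theta)$, and this inequality is excluded on $\mathcal E$. A union bound over the $O(1/\varrho)$ intervals gives tightness.
\end{proof}

\begin{Proposition}\label{sheets}
Fix a slab $(s,s']$ such that $\tau_0(s')-\tau_0(s)\to\bar\tau>0$. Let $u$ and $v$ run over its first and last rows. As a function of $(\sz(u),\sz(v))$, $\cL_n(u;v)$ converges in law, locally uniformly, to $\cL(\cdot,0;\cdot,\bar\tau)$.
\end{Proposition}

\begin{proof}
The class $\mathfrak A$ is invariant under translations and under rotation by $\pi$. We may take $s=0$, and to lighten notation we take $\bar\tau=1$. Write $\cS_n(x,z)$ for the function in question. By Proposition~\ref{lines}, each $\cS_n(x,\cdot)$ converges to a copy of $\cA_1(\cdot-x)$, and likewise in the other variable. By path crossing, $\cS_n(x,z')-\cS_n(x,z)$ is monotone in $x$ for $z<z'$, and symmetrically. Hence $\cS_n$ is tight.

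Let $(\tilde\cS,\cA)$ be a subsequential limit of $(\cS_n,A^n)$. Couple an Airy sheet $\cS$ to $\cA$ as in \eqref{sheet}. It suffices to show that $\tilde\cS(x,z)=\cS(x,z)$ for rational $x>0$ and $z$, since the origin can be moved to the left.

Place the weights $\ell_k(I)-\ell_k(I-1)$ on a lattice of $J$ rows, with $k=1$ on top, and let $\hat L$ be its last passage time. The RSK isometry \cite{DNV2,NY} says that $\hat L$ equals the original passage time between any point of the bottom row and any point of the top row. Let $u$ be in the bottom row, and let $p$ be a point of row $k$ to the right of $u$. On the top row, to the right of $p$, put
\[
D(I)=\hat L(u,I)-\hat L(p,I).
\]
Let $I'<I<I''$. A geodesic from $u$ to $I$ must meet a geodesic from $p$ to $I'$ or one from $p$ to $I''$. Exchanging their final parts gives $D(I)\le\max\{D(I'),D(I'')\}$. That is, $D$ is quasiconvex.

Quasiconvexity survives limits and the addition of constants. By Proposition~\ref{lines}, the function $\tilde\cS(x,\cdot)-\cA[(y,k)\to\cdot\,]$ is quasiconvex on $(y,\infty)$ for all $y$ and $k$. By \eqref{sheet}, $D=\tilde\cS(x,\cdot)-\cS(x,\cdot)$ is quasiconvex on the rationals. But $D$ is a difference of two copies of the stationary Airy process. So $\E D(z)=0$, and the Ces\`aro averages of $D$ along the positive and the negative integers tend to $0$ in probability. Hence $\liminf D\le0$ at both ends, and quasiconvexity gives $D\le0$. Since $\E D(z)=0$, we get $D=0$.
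\end{proof}

\begin{Lemma}\label{maxineq}
Let $\mathcal B=\{v\colon 1\le j\le n,\ |\sz(v)|\le1\}$. Uniformly over $\mathfrak A$ and large $n$,
\[
\pr\big(\cL_n(u;v)>\rho\text{ for some }u,v\in\mathcal B\big)\le Ce^{-\rho}.
\]
\end{Lemma}

\begin{proof}
Let $u_0$ and $v_0$ be the sites with $\sz$ nearest to $0$ in the rows $-n$ and $2n$. By Proposition~\ref{lines}, applied along subsequences, there is a constant $C$ with the following property. For every $v\in\mathcal B$, each of $\cL_n(v+e_2;v_0)$ and $\cL_n(u_0;v-e_2)$ is at least $-C$ with probability at least $1/2$.

Reveal the rows upward until one contains the end $v$ of a bad pair. The higher rows are independent of what has been revealed. So with at least half of the probability in question, $\cL_n(u;v_0)>\rho-C-1$ for some $u\in\mathcal B$. Now reveal the rows downward until such a $u$ appears. With at least a quarter of the probability, $\cL_n(u_0;v_0)>\rho-2C-2$. The tail bound in Proposition~\ref{lines} finishes the proof.
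\end{proof}

\section{Perturbations of the weights}\label{s:pert}

From now on $(\alpha,\beta)$ is the pair attached to $\Gamma$. For real $c$ put
\[
w^c_v=w_v(\alpha_i+\beta_j-cn^{-2/3}).
\]
These weights are nondecreasing in $c$. Define $\|\gamma\|^c$ and $\cL^c_n$ from them, keeping the centering $\Phi$. Let $\cT_R=\{v\colon 0\le s(v)\le s_*,\ |\sz(v)|\le R\}$. The symbols $\Delta\sz$, $\Delta s$ and $\Delta\tau_0$ denote increments between the ends of a path.

For any $\nu$, the weights $w^c$ also come from the separable pair
\[
\big(\alpha-\nu n^{-1/3},\ \beta+\nu n^{-1/3}-cn^{-2/3}\big).
\]
Let $\Phi'$ and $\sz'$ be the coordinates of this pair. Suppose $|\nu|$ and $|c|^{1/2}$ are $O(R)$, where $R\le n^{1/3}/C$. On $\cT_R$, Taylor expansion gives
\begin{equation}\label{taylor}
n^{2/3}(\Phi'-\Phi)=2\nu\sz+\nu^2\tau_0+cs+O(R^3n^{-1/3}),\qquad
\Delta\sz'=\Delta\sz+O\big((|\nu|+|c|n^{-1/3})\Delta s+R^2n^{-1/3}\big).
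\end{equation}

\subsection{Uniform bounds}

\begin{Lemma}\label{env}
{\rm(a)} Fix $\nu$ and $c$. For $C\le R\le n^{1/3}/C$, outside an event of probability $CRe^{-\sqrt R}$, every path with both ends in $\cT_R$ satisfies
\[
\|\gamma\|^{cR^2}\le2\nu R\,\Delta\sz+R^2(\nu^2\Delta\tau_0+c\,\Delta s)+C\big(R^{3/2}+R^3n^{-1/3}\big).
\]
{\rm(b)} Fix $R$. For small $\delta$ and $n\ge n(\delta)$, outside an event of probability $\delta$, every path with both ends in $\cT_R$ and $\Delta s\le\delta$ satisfies
\[
\|\gamma\|^{R}\le C\delta^{0.3}-\delta^{-0.35}|\Delta\sz| .
\]
\end{Lemma}

\begin{proof}
Cover the rows by overlapping bands of order $\delta n$ rows, so that every path with $\Delta s\le\delta$ lies in one band. Cut each band into boxes of width of order $\delta^{2/3}$ in the coordinate $\sz'$. Apply Lemma~\ref{maxineq} to the tilted pair, with $n$ replaced by the height of the band. Outside an event of probability $Ce^{-\rho}$ per box, any path with both ends in a box has weight at most $C\rho\delta^{1/3}$ when centered by $\Phi'$.

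Now split an arbitrary path at its last exits from the successive boxes between its ends. This produces $O(1+\delta^{-2/3}|\Delta\sz'|)$ pieces of the above kind. By \eqref{taylor},
\[
\|\gamma\|^c\le2\nu\Delta\sz+\nu^2\Delta\tau_0+c\Delta s+C\rho\big(\delta^{1/3}+\delta^{-1/3}|\Delta\sz'|\big)+O(R^3n^{-1/3}).
\]
For (a), use this with $(\nu R,cR^2)$ in place of $(\nu,c)$, with $\delta=s_*$ and $\rho=\sqrt R$. There are $O(R)$ boxes. For (b), use $\nu=\pm\delta^{-0.35}$, with sign opposite to that of $\Delta\sz$, and $\rho=\delta^{-0.01}$. There are $O(\delta^{-5/3})$ boxes.
\end{proof}

\subsection{Rigidity}

Changing $c$ alters the weights at random. The next lemma shows that in the limit its effect is deterministic.

\begin{Lemma}\label{rigid}
Let $\cL^0$ and $\cL^1$ be directed landscapes, run on the clock $\tau_0(s)$, such that the pair has independent increments in time. Suppose that $\cL^0\le\cL^1+c\,\Delta s$ for some constant $c>0$. Then $\cL^0=\cL^1$.
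\end{Lemma}

\begin{proof}
We use $s$ as the time variable. Fix $p=(z,s)$ and $p'=(z',s')$, and let $Y=\cL^1(p;p')-\cL^0(p;p')$. Divide $[s,s']$ at points $s_0,\dots,s_M$ into equal intervals of length $\delta$. Put
\[
U_l=\max_x\big(\cL^1(p;x,s_l)+\cL^0(x,s_l;p')\big)+cl\delta,
\]
with $U_0=\cL^0(p;p')$ and $U_M=\cL^1(p;p')+cM\delta$. Each $U_l$ has a Tracy--Widom law, so it is integrable.

Up to the terms $cl\delta$ and $c(l-1)\delta$, the variables $U_l$ and $U_{l-1}$ are the same functional of the $l$-th slab of $\cL^1$ and of $\cL^0$, respectively. This functional depends only on the other slabs. Hence $U_l\ge U_{l-1}$, and $d_l=U_l-U_{l-1}-c\delta$ has conditional mean zero given the other slabs. Also
\[
\sum_l d_l=Y,\qquad \sum_l|d_l|\le Y+2c(s'-s).
\]

We next approximate $Y$ by a variable $Y_l$ that does not depend on slab $l$. Fix $\epsilon>0$. If slab $l$ lies within $\epsilon$ of $s$ or of $s'$, replace $\cL^i(p;p')$ by $\cL^i(z,s+\epsilon;z',s'-\epsilon)$ in the definition of $Y$. Otherwise replace it by $\max_x(\cL^i(p;x,s_{l-1})+\cL^i(x,s_l;p'))$. By continuity and \eqref{Lbound}, $\max_l|Y-Y_l|\to0$ almost surely as $M\to\infty$ and then $\epsilon\to0$. By dominated convergence,
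\[
\E[Y\arctan Y]=\sum_l\E\big[d_l(\arctan Y-\arctan Y_l)\big]\longrightarrow0 .
\]
So $Y=0$.
\end{proof}

Let $\mathcal D\subset[0,s_*]$ be a countable dense set, closed under midpoints, that contains the times of interest. By a \emph{dyadic} number we mean a power of $2$.

\begin{Proposition}\label{coupling}
Every subsequence has a further subsequence along which the variables $E_v$ can be realized, for all $n$, on one probability space with a directed landscape $\cL$, so that almost surely the following hold.
\begin{enumerate}\itemsep=0pt
\item[(P1)] For rational $c$ and each slab $(s,s']$ with ends in $\mathcal D$, $\cL^c_n$ converges locally uniformly to
\[
\cL(\cdot,\tau_0(s);\cdot,\tau_0(s'))+c(s'-s).
\]
\item[(P2)] Let $\nu,c$ be rational, and let $R_n\to\infty$ be dyadic with $R_n=o(n^{1/3})$. Uniformly over paths with ends in $\cT_{R_n}$,
\[
\|\gamma\|^{cR_n^2}\le2\nu R_n\Delta\sz+R_n^2\big(\nu^2\Delta\tau_0+c\Delta s+o(1)\big).
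\]
\item[(P3)] For every $R$, all small $\delta$, and then all large $n$, every path with ends in $\cT_R$ and $\Delta s\le\delta$ has
\[
\|\gamma\|^R\le\delta^{1/4}-\delta^{-1/3}|\Delta\sz| .
\]
\item[(P4)] In a fixed large box of side $O(n)$, eventually $\max E_v\le3\log n$. For rational $\rho>0$, the passage times for the weights $w_v(\rho)$ equal $\Lambda(\rho;v-u)+o(n)$, uniformly over $u\le v$ in the box.
\end{enumerate}
\end{Proposition}

\begin{proof}
By Proposition~\ref{sheets} and \eqref{taylor}, the sheets in (P1) are tight. Consider a joint limit. For each $c$, the limit sheets minus $c(s'-s)$ are Airy sheets of the right scales, independent over disjoint slabs. The sheet over a union of two slabs dominates the composition of the two sheets and has the same law. So it equals that composition. Thus for each $c$ these sheets are the restriction of a directed landscape. These landscapes have jointly independent increments. Since $w^c$ is monotone in $c$, Lemma~\ref{rigid} shows that they coincide.

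By Lemma~\ref{env}(a), the largest dyadic $R\le n^{1/3}/C$ at which that bound fails is tight. Include these variables in a Skorokhod representation. Include also the indicators of failure in Lemma~\ref{env}(b), for integer $R$ and dyadic $\delta$. This gives (P2), and the Borel--Cantelli lemma gives (P3). Property (P4) holds in probability, by a union bound and the shape theorem, so we may include it too.
\end{proof}

\section{Asymptotics of the general model}\label{s:asym}

We work in the coupling of Proposition~\ref{coupling}. A height $h$ at a site $v$ has the scaled value
\[
\sh=n^{-1/3}\big(h-n\Phi(v/n)\big).
\]
The \emph{size} of a path with a given input is the maximum of $|\sz|$ and $|\sh|^{1/2}$ along it. By \eqref{expand} and (P4), the jump $F_v(h)-h$ at a point with $|\sz|,|\sh|^{1/2}\le R=o(n^{1/3})$ satisfies
\begin{equation}\label{compare}
F_v(h)-h\le w_v^c\ \text{ if }\ c\ge a\sz^2+b\sh+e,\qquad
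F_v(h)-h\ge w_v^c\ \text{ if }\ c\le a\sz^2+b\sh-e,
\end{equation}
where $e=C(R^3+\log n)n^{-1/3}$.

We will use the following discrete Gronwall inequality twice. Let $s_0<\dots<s_M$ have step $\delta$. Suppose that $|h_l|\le K$, that $h_l-h_{l-1}\le\epsilon$, and that
\[
h_l-h_{l-1}\le d_l+\delta\big(b(s_l)h_{l-1}+K|h_l-h_{l-1}|+\epsilon\big).
\]
Then
\begin{equation}\label{gronwall}
\lambda(s_M)h_M-\lambda(s_0)h_0\le\sum_l\lambda(s_l)d_l+C_K(\delta+\epsilon).
\end{equation}
Indeed, $\sum|h_l-h_{l-1}|\le2K+2M\epsilon$, and $\lambda(s_l)(1+\delta b(s_l))=\lambda(s_{l-1})+O(\delta^2)$.

\subsection{Localization}

\begin{Lemma}\label{local}
Assume {\rm(R2)}. Consider a sequence of paths, with times in $[0,s_*]$, of size $o(n^{1/3})$. Suppose that $\sz$ is bounded at both ends, that $\sh$ is bounded at the start, and that $\sh$ is bounded below at the end. Then the sizes are bounded.
\end{Lemma}

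\begin{proof}
Suppose not. Along a subsequence the size lies in $(R_n/2,R_n]$, with $R_n\to\infty$ dyadic, and the initial and final times converge. Put $\hat z=\sz/R_n$ and $\hat h=\sh/R_n^2$. Apply \eqref{compare} and (P2), with $c$ running over an arbitrarily fine finite net. For each rational $\nu$ we get, uniformly over segments of the path,
\begin{equation}\label{seg}
\Delta\hat h\le2\nu\Delta\hat z+\nu^2\Delta\tau_0+\Delta s\,\sup\big(a\hat z^2+b\hat h\big)+o(1).
\end{equation}
The supremum is over the segment.

Since $|\hat h|\le1$, taking $|\nu|$ large shows that $\hat z$ is asymptotically equicontinuous. Along a further subsequence it converges uniformly to a function $\pi$ that vanishes at both ends. Taking $\nu=0$ gives $\Delta\hat h\le C\Delta s+o(1)$. So on each interval of a mesh of step $\delta$, $\hat h$ stays between its two end values, up to $O(\delta)+o(1)$.

Pass to the limit in \eqref{seg} on each mesh interval, optimize over $\nu$, and apply \eqref{gronwall}. We get
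\[
0\le-\sum_l\lambda(s_l)\frac{(\pi(s_l)-\pi(s_{l-1}))^2}{\tau_0(s_l)-\tau_0(s_{l-1})}+\int\lambda a\pi^2+o_\delta(1).
\]
Hence $\pi$, extended by zero, lies in $H_0^1$ and has $\mathcal Q(\pi)\le0$. By (R2), $\pi=0$.

The same estimate now shows that $\lambda\hat h$ increases by at most $o(1)$ along any segment. It starts at $o(1)$ and ends above $-o(1)$, so $\hat h\to0$ uniformly. This contradicts the choice of $R_n$.
\end{proof}

\subsection{Paths near the characteristic}

Fix $s<s'$ in $\mathcal D$. Divide $[s,s']$ into $M=2^k$ equal intervals of length $\delta$. For points $z_0=z,z_1,\dots,z_M=z'$ put
\[
\cL_l=\cL\big(z_{l-1},\tau_0(s_{l-1});z_l,\tau_0(s_l)\big),\qquad
\Sigma=\sum_{l=1}^M\lambda(s_l)\big(\cL_l+\delta\,a(s_l)z_l^2\big),
\]
and define
\[
\cM(z,s;z',s')=\sup_R\ \limsup_{k\to\infty}\ \max_{|z_l|\le R}\Sigma .
\]
The law of $\cM$ depends only on the functions $(\kappa,a,b)$.

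Consider paths across the slab $(s,s']$ whose end positions tend to $z$ and $z'$, and whose scaled input tends to a finite limit $\sh_0$. If $\sh_1$ is the scaled final height, call $\lambda(s')\sh_1-\lambda(s)\sh_0$ the \emph{gain} of the path.

\begin{Proposition}\label{tube}
Assume {\rm(R2)}. Then $\cM$ is finite, and for any such sequences of endpoints and inputs the following hold.
\begin{enumerate}\itemsep=0pt
\item[(i)] Along any sequence of paths of size $o(n^{1/3})$, the upper limit of the gain is at most $\cM$.
\item[(ii)] For each $\cM'<\cM$, there is a sequence of paths of bounded size whose gains have lower limit at least $\cM'$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(i) We may assume that the gain is bounded below. By Lemma~\ref{local} the size is then bounded. By \eqref{compare} and (P3), every segment with $\Delta s\le\delta$ has
\[
\Delta\sh\le\delta^{1/4}-\delta^{-1/3}|\Delta\sz|+o(1).
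\]
So within a mesh slab $\sz$ varies by $O(\delta^{1/3})$, and $\sh$ stays between its two end values up to $2\delta^{1/4}$.

Pass to a subsequence along which the positions and heights at the mesh times converge to $z_l$ and $h_l$. In slab $l$, use \eqref{compare} and (P1) with a rational $c$ just above the supremum of $a\sz^2+b\sh$. This gives
\[
h_l-h_{l-1}\le\cL_l+\delta\big(a(s_l)z_l^2+b(s_l)h_{l-1}+C|h_l-h_{l-1}|+C\delta^{1/4}\big).
\]
By \eqref{gronwall}, the limiting gain is at most $\Sigma+C\delta^{1/4}$. Let $k\to\infty$.

(ii) Choose $R$, and for arbitrarily small $\delta$ choose points $|z_l|\le R$ with $\Sigma\ge\cM''$, where $\cM''>\cM'$. The constants below do not depend on $\delta$.

By composition and \eqref{Lbound}, the sum of $\cL_l$ over any interval of indices is at most $C$. The function $\lambda$ is positive and of bounded variation, so decomposing it into its level sets gives the same bound for sums of $\lambda(s_l)\cL_l$. Since $\Sigma\ge\cM''$, these weighted sums are also bounded below. Together with $\cL_l\le C\delta^{1/4}$, this yields
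\[
|\cL_l|\le C,\qquad \delta\sum_l|\cL_l|\le C\delta^{1/4}.
\]

Let $K$ be a large constant. Put $h_0=\sh_0$ and $h_l=h_{l-1}+\cL_l+c_l\delta$, where $c_l$ is a rational number within $\delta$ of
\[
a(s_l)z_l^2+b(s_l)h_{l-1}-K(\delta^{1/4}+|\cL_l|).
\]
Then $\lambda(s_l)h_l-\lambda(s)h_0$ equals the $l$-th partial sum of $\Sigma$, up to $O(K\delta^{1/4})$. In particular the $h_l$ and $c_l$ are bounded.

In slab $l$ take the best path for the weights $w^{c_l}$ between the positions $z_{l-1}$ and $z_l$. Concatenate these paths. By (P1), the $l$-th piece has weight $\cL_l+c_l\delta+o(1)$. Split it at any site, up to its first exit from $\cT_{R+1}$, and apply (P3) to both parts. It follows that the piece stays within $\delta^{1/3}(|\cL_l|+1)$ of $z_l$, and that its running weight stays within $|\cL_l|+2\delta^{1/4}$ of zero.

Form comparison heights by adding the weights $w^{c_l}$ to the input along the path. For $K$ large, these heights satisfy $c_l\le a\sz^2+b\sh-\delta$ throughout slab $l$. By \eqref{compare} and the monotonicity of $F_v$, the true heights dominate them. So the gain is at least $\cM''-O(\delta^{1/4})-o(1)$, which exceeds $\cM'$ for small $\delta$. Applying Lemma~\ref{local} to the path stopped when $\sh$ first exceeds $\log n$ shows that its size is bounded.

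Finally we check finiteness. Taking the $z_l$ on a geodesic of $\cL$ and summing by parts gives $\cM>-\infty$. If $\cM=+\infty$, then (ii) and a diagonal argument give paths of size $o(n^{1/3})$ with unbounded gain. This contradicts Lemma~\ref{local}.
\end{proof}

\subsection{Change of the height variable}

\begin{Proposition}\label{normal}
Assume {\rm(R2)}. Jointly in all arguments,
\[
\cM(z,s;z',s')+\lambda(s')\phi(s')z'^2-\lambda(s)\phi(s)z^2\ \overset{d}{=}\ \cL^V\big(\lambda(s)^2z,\tau(s);\lambda(s')^2z',\tau(s')\big).
\]
\end{Proposition}

\begin{proof}
Suppose first that $b=0$. Then $\lambda=1$, $\phi=0$, $\tau=\tau_0$ and $a\,ds=V\,d\tau$. Evaluating $\Sigma$ along a continuous path gives $\cM\ge\cL^V$. Conversely, take mesh points $|z_l|\le R$ with $\Sigma$ bounded below. By composition and \eqref{Lbound},
\[
|z_l-z_{l'}|\le C|s_l-s_{l'}|^{1/2}.
\]
So a subsequence of the meshes converges to a path $\pi$. By composition and the continuity of $\cL$, we have $\limsup\sum\cL_l\le\|\pi\|$. Hence $\cM\le\cL^V$.

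For general $b$, we realize the same $(\kappa,a,b)$ by an auxiliary model with $\ve=0$. Take $\alpha=\beta=2/\kappa$ and $\dot x=\dot y=\alpha^2$. Near the resulting curve, define $r$ by \eqref{expand} without the error term, and extend it arbitrarily. It suffices to treat this model.

Choose a diffeomorphism $\Theta$ of $\R$, affine near $\pm\infty$, with $\Theta(0)=0$ and $\Theta'(h(s))=\lambda(s)$. Write $\ell=1/\Theta'$. Since $\ve=0$, the heights $n\Theta(h/n)$ are exactly the heights of the model with the same variables $E_v$ and the rates
\[
\tilde r(x,y,\Theta(h))=r(x,y,h)\,\ell(h).
\]

We compute the coefficients of this model. We have $\Phi_\xi=\alpha$ and $\Phi_\eta=\beta$. On $\Gamma$ we have $\dot h=r$, $\kappa=r/(\alpha\beta)$ and $r\ell'=b/\lambda$. The last relation gives $\tilde b=0$. On the diagonal,
\[
\partial_\xi\big[r(x,y,\Phi)\ell(\Phi)\big]=\frac d{ds}(\alpha\ell),
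\]
and likewise for $\eta$. So the image of $\Gamma$ is a characteristic, with $(\tilde\alpha,\tilde\beta)=(\alpha,\beta)/\lambda$. It has
\[
d\tilde s=\lambda^2ds,\qquad \tilde\kappa=\lambda\kappa,\qquad \tilde Z=\lambda^2Z+O(Z^2).
\]

The function $\Theta(\Phi)-\tilde\Phi$ vanishes with its gradient on the diagonal. Its mixed derivative there is $\Theta''\alpha\beta=-\lambda\phi/2$. So it equals $\lambda\phi Z^2+O(Z^3)$. Since $\tilde b=0$, we may replace $\tilde\Phi$ by $\Theta(\Phi)$ when computing $\tilde a$. This gives
\[
\lambda^4\tilde a=2\,\partial_\xi\partial_\eta\big[r(x,y,\Phi)\ell(\Phi)\big]=a\ell+2\frac d{ds}(\alpha\beta\ell')=\frac a\lambda+\frac d{ds}\frac\phi\lambda=\frac{a+\dot\phi+b\phi}\lambda .
\]
Thus $\tilde\tau_0=\tau$ and $\tilde V=\tilde a/\tilde\kappa=V$. In particular (R2) holds for the new model.

Paths of bounded size are the same in the two models. On them,
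\[
\tilde\sz=\lambda^2\sz+o(1),\qquad \tilde\sh=\lambda(\sh+\phi\sz^2)+o(1).
\]
Apply Proposition~\ref{coupling} to both models at once. By Proposition~\ref{tube}, each of $\cM$ and $\tilde\cM$ is the best limiting gain among paths of bounded size. So the left side in the statement equals $\tilde\cM(\lambda(s)^2z,\tilde s;\lambda(s')^2z',\tilde s')$. The case $b=0$ identifies this with the right side.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
Fix convergent sequences $z_n$ and $z_n'$, and take optimal paths for the corresponding values of $G$. Divide their coordinates and heights by $n$. By (P4), applied in small boxes where $r$ is nearly constant, the resulting curves are precompact and every limit is admissible.

A limit starts at $\Gamma(s)$. By Proposition~\ref{tube}(ii), it ends above $(x(s'),y(s'))$ at height at least $h(s')$. Precede it by $\Gamma|_{[0,s]}$. Then continue it above the rest of $\Gamma$, with $\dot h=\Lambda$. By comparison of ordinary differential equations, the new curve ends at height at least $h_*$. By (R1) it is $\Gamma$.

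So the optimal paths have size $o(n^{1/3})$. By Proposition~\ref{tube}, their gains converge to $\cM$. Since the sequences $z_n$, $z'_n$ were arbitrary, the convergence is locally uniform. Replacing $\Phi$ by $\Psi$ adds the two quadratic terms of Proposition~\ref{normal}. Every subsequence thus has a further subsequence with the stated limit.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{dichotomy}}]
Suppose that $V$ does not change sign on $[\tau_1,\tau_2]$ and is not identically zero there. We claim that $X^V=\cL^V(0,\tau_1;0,\tau_2)$ and $X=\cL(0,\tau_1;0,\tau_2)$ have different laws.

The two variables are ordered, so equality in law would force $X^V=X$. If $V\ge0$, testing on a geodesic then shows that the geodesic vanishes wherever $V\ne0$. If $V\le0$, there are paths $\pi_k$ with $\|\pi_k\|\to X$ and $\int|V|\pi_k^2\to0$. In both cases, by continuity of $\cL$,
\[
\cL(0,\tau_1;0,\tau)+\cL(0,\tau;0,\tau_2)=X\qquad\text{whenever }V(\tau)\ne0,\ \tau_1<\tau<\tau_2 .
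\]
Take expectations. The Tracy--Widom mean is nonzero and the cube root is strictly concave, so this is impossible. The claim follows, and together with Lemma~\ref{curv} it gives (i).

For (ii), take $[\tau_1,\tau_2]=[0,\tau(s_*)]$, and let $\pi$ be the geodesic. Then
\[
X-C\max\pi^2\le X^V\le X .
\]
Conditionally on $X>\rho$, the path $\rho^{1/4}\pi$ converges uniformly in law to a multiple of a Brownian bridge as $\rho\to\infty$ \cite{GHZ}. So for each $\epsilon>0$ and large $\rho$,
\[
\tfrac12\pr(X>\rho+\epsilon)\le\pr(X^V>\rho)\le\pr(X>\rho).
\]
The Tracy--Widom upper tail is $\exp(-\frac43\rho^{3/2}+O(\log\rho))$, and its lower tail has a cubic exponent. Hence the only affine image of $X$ that obeys these bounds is $X$ itself. The claim excludes that case.
\end{proof}

\section{The elliptic sampling algorithm}\label{s:ell}

\subsection{The $S\mapsto S+1$ step}

We use the notation of \cite[Section~5]{Be}. A tiling is a family of $N$ non-intersecting paths of length $T$, and the algorithm raises the side $S$ of the hexagon by one at each step. The particles at $(t+1,S+1)$ are sampled from those at $(t,S+1)$ and $(t+1,S)$. Particles that occupy the same positions in both configurations form blocks. A block $\{k,\dots,k+l-1\}$ leaves a hole at $k+j$, for $0\le j\le l$, with probability proportional to $\prod_{i<j}\mathfrak p(k+i)$, where
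\[
\mathfrak p(x)=\frac{q\,\theta_p(q^{x-t-S+T-1},q^{x-t-T-1}v_1,q^{x+t+1}v_2,q^{x-t-S-1}v_1v_2,q^{2x-t-S+1}v_1v_2)}{\theta_p(q^{x+1},q^{x-2t-S-1}v_1,q^{x-S+T+1}v_2,q^{x-T+1}v_1v_2,q^{2x-t-S-1}v_1v_2)} .
\]
Here $\theta_p(z)=\prod_{k\ge0}(1-p^kz)(1-p^{k+1}/z)$, and several arguments denote a product.

One convention is left implicit in \cite{Be}. The step is built from the difference operator with parameters $(B,C,F)$. This operator multiplies these three parameters by $q^{1/2}$ and the other three by $q^{-1/2}$. In terms of the hexagon, this is the map $(S,v_1,v_2)\mapsto(S-1,v_1/q,qv_2)$. So $q^{-S}v_1$ and $q^Sv_2$ stay fixed during a run.

We take $p\in(-1,1)$, and
\[
q=e^{2\pi\mathrm i/n},\quad v_1=q^Se^{2\pi\mathrm i\mu_1},\quad v_2=q^{-S}e^{2\pi\mathrm i\mu_2},\quad N=n\sN+O(1),\quad T=n\sT+O(1),
\]
with $\mu_1$, $\mu_2$ real. We assume that none of the intervals
\begin{equation}\label{pos}
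\mu_1+[-2\sT,\sN],\qquad \mu_2+[-\sT,\sN+\sT],\qquad \mu_1+\mu_2+[-\sT,2\sN]
\end{equation}
contains an integer. These intervals are the ranges, over the run, of the arguments of the three lozenge weights. So we are in the trigonometric positivity regime of \cite{Be}.

For $t+S\le T$, let $N-G(t,S)$ be the lowest unoccupied position. This hole marks the edge of the frozen region at the lower left corner of the hexagon. We have $G(t,0)=G(0,S)=0$. The lowest block is $\{0,\dots,l-1\}$, where
\[
l=N-\max\{G(t,S+1),G(t+1,S)\}.
\]
Hence, given the past, $G(t+1,S+1)$ is distributed on $[N-l,N]$ with weights whose consecutive ratios are $1/\mathfrak p$.

Put $[u]=\sin(\pi u)\prod_{k\ge1}|1-p^ke^{2\pi\mathrm iu}|^2$. Write $(x,y,h)=(t,S,G)/n$ and $\sx=\sN-h$. The exponential prefactors cancel, and we get $1/\mathfrak p=\sq+O(1/n)$ for $x+y$ bounded away from $\sT$, where
\begin{equation}\label{qell}
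\sq=\frac{[\sx]\,[\sx-2x+\mu_1]\,[\sx-2y+\sT+\mu_2]\,[\sx-\sT+\mu_1+\mu_2]}{[\sx-x-y+\sT]\,[\sx-x+y-\sT+\mu_1]\,[\sx+x-y+\mu_2]\,[\sx-x-y+\mu_1+\mu_2]} .
\end{equation}
Let $\wp=-(\log|[u]|)''$. The addition formula says that $[u+v][u-v]$ is a constant multiple of $[u]^2[v]^2(\wp(v)-\wp(u))$. It turns \eqref{qell} into a cross-ratio:
\begin{equation}\label{cross}
\sq=\frac{(f_1-f_3)(f_2-f_4)}{(f_2-f_3)(f_1-f_4)},\qquad 1-\sq=\frac{(f_1-f_2)(f_4-f_3)}{(f_2-f_3)(f_1-f_4)},
\end{equation}
with
\[
f_1=\wp(x-\tfrac{\mu_1}2),\quad f_2=\wp(y-\sT+\tfrac{\mu_1}2),\quad f_3=\wp(\sx-x+\tfrac{\mu_1}2),\quad f_4=\wp(\sx-y+\mu_2+\tfrac{\mu_1}2).
\]

Consider the region $x,y\ge0$, $x+y<\sT$, $0\le h\le\sN$. The numerator of $1-\sq$ is
\[
[x+y-\sT]\,[x-y+\sT-\mu_1]\,[x-y+\mu_2]\,[2\sx-x-y+\mu_1+\mu_2],
\]
up to a constant. By \eqref{pos} it does not vanish in the region. Also $\sq>0$ for $h<\sN$, and $\sq=0$ at $h=\sN$. Therefore $0\le\sq<1$ throughout.

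Summing the nearly geometric weights, we see that for $h$ bounded away from $\sN$ the hole moves one more unit with conditional probability $\sq+O(1/n)$. So $G$ follows \eqref{rec}, with $\ve=1$ and $r=-\log\sq$.

\subsection{Flatness}

\begin{Proposition}\label{flat}
Let $\ve=1$, and let $\Gamma$ be a characteristic. Suppose that, near the box
\[
\mathcal B=[0,x_*]\times[0,y_*]\times[0,h_*],
\]
the function $\sq=e^{-r}$ has the form \eqref{cross} for some smooth maps $f_1(x)$, $f_2(y)$, $f_3(x+h)$, $f_4(y+h)$ into $\R\mathbb P^1$. Then $\cK=0$ on $\mathcal B$, and $\Gamma$ is regular.
\end{Proposition}

\begin{proof}
Since $0<\sq<1$, the four values are distinct at each point. By a M\"obius transformation we may assume that $(f_1,f_3,f_4)=(1+m_1,1,0)$ at the origin. Then $f_2=-m_2$ there. Where the $f_i$ are finite, put
\[
M_1=\frac{f_1-f_3}{f_3-f_4},\qquad M_2=\frac{f_4-f_2}{f_3-f_4}.
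\]
Then $\frac{M_1}{1+M_1}\frac{M_2}{1+M_2}=\sq$. Moreover the form
\[
(f_3-f_4)(dh-M_1dx-M_2dy)=f_3\,d(x+h)-f_4\,d(y+h)-f_1\,dx+f_2\,dy
\]
is exact. Call it $d\Omega$, with $\Omega=0$ at the origin.

Where $M_1,M_2>0$, the level sets of $\Omega$ are therefore graphs of solutions of
\[
m^{-1}(h_x)+m^{-1}(h_y)=r .
\]
Equations \eqref{char} are the characteristic equations of this first order PDE. So $\Gamma$ stays on $\{\Omega=0\}$, with $M_i=m_i$, as long as the $f_i$ are finite. If one of the $f_i$ became infinite, then $M_1$ or $M_2$ would tend to $0$, $-1$ or $\infty$. This is impossible, so the $f_i$ are finite along all of $\Gamma$.

Each of $x$, $y$, $x+h$ and $y+h$ has the same range on $\mathcal B$ as on $\Gamma$. Hence the $f_i$ are finite on $\mathcal B$. Being distinct, they keep their order, so $M_1$, $M_2$ and $f_3-f_4$ are positive on $\mathcal B$.

By the variational formula for $\Lambda$, the function $\Omega$ is nonincreasing along admissible curves in $\mathcal B$. It is constant only along curves that follow the characteristic direction. On the top face of $\mathcal B$ we have $\Omega>0$, except at the endpoint of $\Gamma$. So an admissible curve from the origin that reaches the height $h_*$ within $\mathcal B$ does so at that endpoint, and it coincides with $\Gamma$. This proves (R1).

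For the curvature, let
\[
P=\partial_h(\partial_x+\partial_y-\partial_h)=\partial_x\partial_y-(\partial_x-\partial_h)(\partial_y-\partial_h),
\]
so that $\cK=P\log(1-\sq)-\partial_x\partial_y\log\sq$. The first form of $P$ shows that it annihilates $\log|f_1-f_2|$ and $\log|f_3-f_4|$. The second form shows that it agrees with $\partial_x\partial_y$ on $\log|f_2-f_3|$ and $\log|f_1-f_4|$. Finally, $\partial_x\partial_y$ annihilates $\log|f_1-f_3|$ and $\log|f_2-f_4|$. By \eqref{cross}, $\cK=0$. In particular (R2) holds.
\end{proof}

\begin{Theorem}\label{elliptic}
Run the elliptic sampling algorithm under the assumption \eqref{pos}. Let $\Gamma$ be any characteristic of $r=-\log\sq$, with $\sq$ given by \eqref{qell}, such that $x_*+y_*<\sT$ and $h_*<\sN$. Let $\mathcal G_n(0,0;z,s)$ be the rescaled position of the extreme hole, defined from $G(t,S)$ as in Section~{\rm\ref{s:model}}. Then
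\[
\mathcal G_n(0,0;z,s)\longrightarrow\cL\big(0,0;z,\tau(s)\big)
\]
in law, locally uniformly in $z$ and jointly for finitely many $s\in(0,s_*]$. That is, the edge of the tiling converges to the KPZ fixed point with narrow wedge initial data, and the step of the algorithm plays the role of time.
\end{Theorem}

\begin{proof}
Modify the rates outside a neighborhood of $\mathcal B$ so that they satisfy the assumptions of Section~\ref{s:model}. By Proposition~\ref{flat} and Lemma~\ref{curv}, Theorem~\ref{main} applies with $V=0$. The modified and the original processes agree until the height leaves that neighborhood. Since $G$ is monotone, the probability that this happens at the relevant sites tends to zero.
\end{proof}

\begin{Remark}
The theorem covers the whole arc of the arctic boundary traced by this hole. Fix $x_*,y_*>0$ with $x_*+y_*<\sT$. Modify the rates above the height $\sN-\epsilon$, and apply Proposition~\ref{exist}. Either a characteristic ends above $(x_*,y_*)$ below that height, or one reaches the height $\sN-2\epsilon$ earlier. If the second case occurs for every $\epsilon$, then $G/n\to\sN$, and the hole has reached the side of the hexagon.

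The same proof applies to the uniform algorithm of \cite{BG}. There $\sq=\sx/(\sx+\sT-x-y)$, which is \eqref{cross} with $(f_1,f_2,f_3,f_4)=(-x,\,y-\sT,\,\sx-x,\,\infty)$.
\end{Remark}

\appendix

\section{Regular characteristics}\label{app}

\begin{Proposition}\label{exist}
Let $x_*,y_*>0$. Among the admissible curves from the origin that end above $(x_*,y_*)$, there is one of maximal final height. Every such curve is a characteristic, and all its proper initial segments are regular.
\end{Proposition}

\begin{proof}
Parametrize curves by $x+y$, with control $\dot x\in[0,1]$. A maximal curve exists by compactness, since $\Lambda$ is concave in the velocity. It satisfies $\dot h=\Lambda$.

Apply Pontryagin's maximum principle, with costates $p_1$ and $p_2\ge0$ for $x$ and $h$. The costate $p_2$ solves a homogeneous linear equation. If it vanished, then $p_1$ would be a nonzero constant and the curve would run along an axis. So $p_2>0$. Maximizing $p_1\dot x+p_2\Lambda$ then gives $0<\dot x<1$ and $p_1/p_2=m_2-m_1$, where $(\alpha,\beta)$ attains the infimum defining $\Lambda$. In particular $\sigma_1\dot x=\sigma_2\dot y$. In the parameter $s$, the costate equations become
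\[
\frac d{ds}(m_2-m_1)=r_x-r_y-r_h(m_2-m_1).
\]
Together with $\alpha+\beta=r$, this is \eqref{char}. Call the curve $\Gamma$.

Suppose that a proper initial segment of $\Gamma$ had a competitor violating (R1). Continuing the competitor above the rest of $\Gamma$ gives a maximal curve, hence a characteristic, which shares an arc with $\Gamma$. By uniqueness for \eqref{char}, it is $\Gamma$. So (R1) holds.

Next, perturb $\Gamma$ to the curve $\eta=s$, $Z=\epsilon\pi(s)$, with $\dot h=\Lambda$ and $\pi$ smooth and vanishing at both ends. By \eqref{expand}, the function $g=h-\Phi$ satisfies
\[
\dot g=-\dot Z^2/\kappa+aZ^2+bg+O(\epsilon^3).
\]
So $\lambda(s_*)g(s_*)=-\epsilon^2\mathcal Q(\pi)+O(\epsilon^3)$, and maximality gives $\mathcal Q\ge0$. A null vector of $\mathcal Q$ solves a second order linear equation. If it is supported in a proper initial segment, it vanishes on an interval, and hence identically. This gives (R2).
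\end{proof}

\end{document}
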